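\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\TT}{\widetilde{T}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The exact Batchelor spectrum for a deterministically driven passive scalar}
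\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the small-scale spectrum of a passive scalar stirred by alternating sawtooth shears and fed by a deterministic, time-periodic source. For every shear amplitude $\alpha>2$, every Lipschitz source, and every diffusivity $\kappa\in[0,1]$, the Fourier mass below wavenumber $N$ is $(\chi/\lambda)\log\min(N,\kappa^{-1/2})$ up to a bounded error. Here $\chi$ is the limiting dissipation rate and $\lambda$ is the Lyapunov exponent. We also compute the asymptotic mass of each shell $N<|k|\le RN$, including the diffusive cutoff, and show that $\chi>0$ unless the source integrates to zero along every periodic particle path. Liss and Mattingly had proved two-sided cumulative bounds for $\kappa=0$, large $\alpha$, and pulsed or specially structured sources.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\small\tableofcontents}

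\section{Introduction}

A dye stirred by a spatially regular incompressible flow forms ever finer filaments, until molecular diffusion erases them. When the dye is continually replenished, the process is modeled on $\T^2=\R^2/\Z^2$ by
\begin{equation}\label{eq:ADE}
\partial_t\rho^\kappa+u\cdot\nabla\rho^\kappa=\kappa\Delta\rho^\kappa+F,
\end{equation}
where $u$ is divergence free, $\kappa\ge0$, and $F$ is a large-scale source. Batchelor \cite{Bat} computed the long-time spectrum under the assumption that small scales feel a steady strain of rate $\lambda$. If scalar variance is dissipated at rate $\chi$, his formula reads
\begin{equation}\label{eq:Bat}
\sum_{N<|k|\le RN}|\hat\rho^\kappa(t,k)|^2\simeq\frac{\chi}{\lambda}\int_N^{RN}e^{-4\pi^2\kappa r^2/\lambda}\,\frac{\mathrm{d}r}{r},\qquad N\gg1 .
\end{equation}
It makes three assertions: all octaves well below $\kappa^{-1/2}$ carry the same mass, the constant of proportionality is $\chi/\lambda$, and the cutoff is Gaussian.

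We prove all three for the alternating sawtooth flow with a deterministic source. The strain rate is replaced by the Lyapunov exponent in the prefactor, and the Gaussian is averaged over strain histories. The results hold for every amplitude $\alpha>2$ and uniformly in $\kappa$.

\subsection{Background and previous works}

The first rigorous form of Batchelor's law is due to Bedrossian, Blumenthal, and Punshon-Smith \cite{BBPS}. For random velocity fields and a white-in-time source, they showed that the expected mass in $\{|k|\le N\}$ is comparable to $\log N$ when $1\ll N\ll\kappa^{-1/2}$. This is called the \emph{cumulative} law. In the same setting, Cooperman and Rowan \cite{CR} obtained estimates on annuli of constant width. Blumenthal and Huynh \cite{BH} showed that the cumulative law can hold while the \emph{mode-wise} law $|\hat\rho(k)|^2\approx|k|^{-2}$ fails.

With a deterministic source, the contributions injected at different times interfere, and even the positivity of the energy input is in question. The closest work to ours is that of Liss and Mattingly \cite{LM}, who treated the sawtooth flow of \cite{ELM} with $\kappa=0$. For a smooth pulsed source, and an amplitude $\alpha$ that is large depending on the source, they proved that the mass below $N$ is comparable to $\log N/\log\alpha$. For sources acting continuously in time they proved an upper bound in general, and a lower bound and positivity of the flux for a special class. They left open the case $\kappa>0$ and the threshold in $\alpha$ for exponential mixing. More recently, Blumenthal and Cooperman \cite{BC} proved a cumulative law and angular sparsity for smooth shears with random phases and a deterministic source, again for large amplitude and $\kappa=0$. All of these laws hold up to multiplicative constants.

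The picture behind our proof is the wave-packet model of Antonsen, Fan, Ott, and Garcia-Lopez \cite{AFOG}; see also \cite{Kra,Yuan}. Theorem~\ref{thm:spectrum} confirms the type of formula that this model predicts. In dynamical systems, Grotta-Ragazzo and Smania \cite{GS} studied Birkhoff sums as distributions, and for interval maps they related the regularity of these distributions to the asymptotic variance.

\section{Results and discussion}

Let $b(q)=|q-1/2|$ on $[0,1]$, extended periodically. The velocity field is the one in \cite{LM}:
\[
u(t,x,y)=\begin{cases}(0,\,2\alpha b(x)), & t\in[0,1/2)+\Z,\\ (2\alpha b(y),\,0), & t\in[1/2,1)+\Z.\end{cases}
\]
Write $X_t(z)$ for the position at time $t\in\R$ of the particle that is at $z$ at time zero. Set $T=X_1$ and $\LL g=g\circ T^{-1}$. Let $\Sol^\kappa_{\tau,t}$ be the solution operator of the unforced equation from time $\tau$ to time $t$. The values of $DT$ have determinant one and trace $2\pm\alpha^2$, so they are all hyperbolic exactly when $\alpha>2$. \emph{We assume $\alpha>2$ throughout.}

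\subsection{Exponential mixing and the limit cycle}

\begin{theorem}\label{thm:mixing}
For every $\alpha>2$ and $\beta>0$ there are $C,c>0$ such that
\[
\|\LL^ng\|_{H^{-\beta}}\le Ce^{-cn}\|g\|_{H^\beta}
\]
for all $n\ge0$ and all mean-zero $g\in H^\beta(\T^2)$.
\end{theorem}

For large $\alpha$ this is known from \cite{ELM,LM}. The theorem implies that $T$ is ergodic, and we let $\lambda$ denote its positive Lyapunov exponent.

\begin{remark}[The endpoint]
Theorem~\ref{thm:mixing} fails at $\alpha=2$, where $T$ is conjugate to the map studied in \cite{MSW}. As observed there, $T^2$ then fixes a segment pointwise. In our coordinates one such segment is $\{(\frac14-r,1-r):0<r<\frac14\}$. Near its midpoint $T^2$ is a linear shear, so a disc of radius $c/n$ stays in a fixed small disc for $n$ iterations of $T^2$. This rules out an exponential rate.
\end{remark}

Let $F$ be a real Borel function, one-periodic in time, with $\int F(t,z)\dee z=0$ and $\sup_t\|F(t)\|_{W^{1,\infty}}<\infty$. We treat continuous and pulsed sources together by writing the source as $F\dee\nu(t)$, where $\nu$ is either Lebesgue measure or $\sum_{n\in\Z}\delta_n$. The pulsed case with $\kappa=0$ is the discrete-time model of \cite{LM}. For $p\in\N\cup\{\infty\}$ define
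\[
\rho^\kappa_p(t)=\int_{(-p,t]}\Sol^\kappa_{\tau,t}F(\tau)\dee\nu(\tau).
\]
For $p=\infty$ the integral converges in every $H^{-\beta}$, by Theorem~\ref{thm:mixing} if $\kappa=0$ and by the Poincar\'e inequality if $\kappa>0$. For the same reasons, the time-periodic solution $\rho^\kappa_\infty$ attracts all mean-zero $L^2$ data in $H^{-\beta}$. The input over one period and its Green--Kubo variance are
\[
f=\int_{(0,1]}\Sol^0_{\tau,1}F(\tau)\dee\nu(\tau),\qquad \chi=\sum_{n\in\Z}\langle f,\LL^nf\rangle_{L^2}.
\]
The function $f$ is Lipschitz, and $f=F(0)$ in the pulsed case. Since $\rho^0_p(0)=\sum_{n=0}^{p-1}\LL^nf$, Theorem~\ref{thm:mixing} gives
\begin{equation}\label{eq:GK}
\|\rho^0_p(0)\|_{L^2}^2=\chi p+O(1),\qquad \|\rho^0_{p+1}(0)\|_{L^2}^2-\|\rho^0_p(0)\|_{L^2}^2\longrightarrow\chi .
\end{equation}
In particular, $\chi\ge0$.

\subsection{The Batchelor spectrum}

Let $\Pi_{\le N}$ be the projection onto the modes $|k|\le N$.

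\begin{theorem}[Cumulative law]\label{thm:cumulative}
There are $C,c>0$, depending only on $\alpha$ and the source, such that
\begin{equation}\label{eq:cumulative}
\Big|\,\|\Pi_{\le N}\rho^\kappa_\infty(t)\|_{L^2}^2-\frac{\chi}{\lambda}\log\min(N,\kappa^{-1/2})\Big|\le C
\end{equation}
for all $\kappa\in[0,1]$, $N\ge1$, and $t\in\R$. Moreover, for $\kappa\in(0,1]$,
\begin{equation}\label{eq:dissipation}
\Big|\,2\kappa\int_0^1\|\nabla\rho^\kappa_\infty(t)\|_{L^2}^2\dee t-\chi\Big|\le C\kappa^c .
\end{equation}
\end{theorem}

To resolve individual scales we need the wave vector carried by a particle. For almost every $z$, the equation $\dot\omega=-Du(t,X_t(z))^{\top}\omega$ has a nonzero solution $\omega_t(z)$ that decays as $t\to-\infty$. It is unique up to a constant factor (Section~\ref{sec:hyp}). Put
\[
\theta_t(z)=|\omega_t(z)|^{-2}\int_{-\infty}^t|\omega_\tau(z)|^2\dee\tau .
\]
This quantity does not depend on the source, and it lies between two positive constants.

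\begin{theorem}[Spectrum at each scale]\label{thm:spectrum}
Let $\varphi\in C_c(\R^2\setminus\{0\})$ be even. As $N\to\infty$, uniformly in $\kappa\in[0,1]$ and $t\in\R$,
\begin{equation}\label{eq:spectrum}
\sum_{k\in\Z^2}\varphi\Big(\frac kN\Big)|\hat\rho^\kappa_\infty(t,k)|^2=\frac{\chi}{\lambda}\int_{\T^2}\int_0^\infty\varphi\Big(r\frac{\omega_t(z)}{|\omega_t(z)|}\Big)e^{-8\pi^2\kappa N^2r^2\theta_t(z)}\,\frac{\mathrm{d}r}{r}\dee z+o(1).
\end{equation}
With the same uniformity, for every fixed $R>1$,
\begin{equation}\label{eq:shell}
\sum_{N<|k|\le RN}|\hat\rho^\kappa_\infty(t,k)|^2=\frac{\chi}{\lambda}\int_N^{RN}\int_{\T^2}e^{-8\pi^2\kappa r^2\theta_t(z)}\dee z\,\frac{\mathrm{d}r}{r}+o(1).
\end{equation}
In particular, the left side of \eqref{eq:shell} tends to $(\chi/\lambda)\log R$ when $N\to\infty$ and $\kappa N^2\to0$.
\end{theorem}

A steady strain has $\theta=1/(2\lambda)$, and for this value \eqref{eq:shell} is exactly \eqref{eq:Bat}.

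\begin{remark}[Large amplitude]
Fix a pulsed source with $\|f\|_{L^2}=1$. By \cite[Theorem 3.1]{LM}, $\chi=1+O(\alpha^{-c})$, and Section~\ref{sec:hyp} gives $\lambda=2\log\alpha+O(\alpha^{-2})$. So \eqref{eq:cumulative} recovers the bounds of \cite[Theorem 2.1]{LM}, and shows that the coefficient of $\log N/\log\alpha$ tends to $1/2$.
\end{remark}

\begin{remark}[Finer versions of the law]
At each time, the direction of $\omega_t$ lies in a compact set of measure zero. By \eqref{eq:spectrum}, a closed sector missing this set carries mass $o(1)$ per octave. The mode-wise law is therefore false, as anticipated in \cite[Remark 2.1]{LM}. We obtain no rate in \eqref{eq:shell}, and so we do not reach annuli of constant width.
\end{remark}

\subsection{Non-vanishing energy flux}

For a continuous source, the limiting flux of \cite[Theorem 2.4]{LM} equals $\chi/2$; see \eqref{eq:energy}. The next theorem says exactly when it vanishes.

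\begin{theorem}\label{thm:flux}
The following are equivalent.
\begin{itemize}
\item[(1)] $\chi=0$.
\item[(2)] $\rho^0_\infty(0)\in L^2$.
\item[(3)] $\rho^0_\infty(0)$ is Lipschitz.
\item[(4)] $\int_{(0,n]}F(t,X_t(z))\dee\nu(t)=0$ whenever $n\ge1$ and $T^nz=z$.
\end{itemize}
Moreover, $\chi>0$ if either
\begin{equation}\label{eq:criteria}
\int_{(0,1]}F(t,\tfrac12,\tfrac12)\dee\nu(t)\ne0\qquad\text{or}\qquad\|\nabla f\|_{L^\infty}<(\alpha-2)\|f\|_{L^\infty}.
\end{equation}
\end{theorem}

Thus either Batchelor's law holds with a positive constant, or the inviscid limit cycle is Lipschitz. For each $\alpha>2$, the first case occurs for an open dense set of sources.

\begin{remark}[Degenerate sources exist]
Let $g\ne0$ be smooth and supported in a small open disc on which $T$ is affine. The pulsed source $f=g-\LL g$ is smooth and nonzero, and has $\chi=0$. So there is no $\alpha>2$ for which the lower bound in Batchelor's law holds for all nonzero smooth sources.
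\end{remark}

\section{Proof of main theorems}

Here we state two estimates and deduce Theorems~\ref{thm:cumulative} and~\ref{thm:spectrum} from them. The estimates are proved in Sections~\ref{sec:inviscid} and~\ref{sec:diffusion}. Theorems~\ref{thm:mixing} and~\ref{thm:flux} are proved in Section~\ref{sec:mixing}, independently of these estimates. Constants may depend on $\alpha$ and the source, but never on $\kappa$, $N$, or $t$. By periodicity we take $t\in[0,1]$.

\subsection{The two main estimates}

A \emph{symbol} is a function $M(z,\xi)$ on $\T^2\times\R^2$ that is measurable in $z$, smooth in $\xi$, and supported in a fixed ball in $\xi$, with each $\xi$-derivative uniformly bounded. For $N\ge1$ set
\[
\Op_N(M)g(z)=\sum_kM(z,k/N)\hat g(k)e^{2\pi ik\cdot z}=\int_{\R^2}K(z,h)g(z+h/N)\dee h,
\]
where $K(z,h)=\int M(z,\xi)e^{-2\pi ih\cdot\xi}\dee\xi$ is the \emph{kernel} of $M$. The kernel and its $h$-derivatives decay rapidly in $h$, uniformly in $z$. In particular,
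\begin{equation}\label{eq:opbound}
\|\Op_N(M)\|_{L^q\to L^q}\lesssim\sup_z\|M(z,\cdot)\|_{C^3},\qquad1\le q\le\infty .
\end{equation}
Since $\Op_N(M)$ only sees modes $|k|\lesssim N$, it maps $H^{-1}$ to $L^2$ with norm $O(N)$. Constants may depend on the support of $M$ and on bounds for finitely many of its derivatives.

Section~\ref{sec:hyp} fixes a normalization of $\omega_t$ and a stable vector $e^s_t(z)$ with $\omega_t\cdot e^s_t=1$. For $t\in[0,1]$, both have length comparable to one and are Lipschitz in $t$, uniformly in $z$.

\begin{proposition}[Inviscid spectrum]\label{prop:inviscid}\hfill
\begin{itemize}
\item[(a)] Let $M$ be a real symbol, even in $\xi$ and supported in an annulus. Define its profile by $m_z(s)=M(X_t(z),e^s\omega_t(z))$. Then
\[
\lim_{N\to\infty}\|\Op_N(M)\rho^0_\infty(t)\|_{L^2}^2=\frac{\chi}{\lambda}\int_{\T^2}\int_\R m_z(s)^2\dee s\dee z .
\]
The convergence is uniform over any family of pairs $(M,t)$ with uniform symbol bounds and a common annulus, whose profiles lie in a compact subset of $L^\infty(\T^2;C^3)$.
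\item[(b)] $\|\Pi_{\le N}\rho^0_\infty(t)\|_{L^2}^2=(\chi/\lambda)\log N+O(1)$ for $N\ge1$.
\end{itemize}
\end{proposition}

Define a bounded field of matrices $\Sigma_t$ by
\begin{equation}\label{eq:Sigma}
\Sigma_t(X_t(z))=\Big(\int_{-\infty}^t|\omega_\tau(z)|^2\dee\tau\Big)\,e^s_t(z)\otimes e^s_t(z).
\end{equation}

\begin{proposition}[Effect of diffusion]\label{prop:diffusion}
Fix $M\in C_c^\infty(\R^2)$ and $B\ge1$, and put
\[
M^\kappa(w,\xi)=M(\xi)\exp\big(-4\pi^2\kappa N^2\,\xi\cdot\Sigma_t(w)\xi\big).
\]
There is $c>0$ such that for $0<\kappa\le1$ and $1\le N\le B\kappa^{-1/2}$,
\[
\|\Op_N(M)\rho^\kappa_\infty(t)-\Op_N(M^\kappa)\rho^0_\infty(t)\|_{L^2}\lesssim_{M,B}\kappa^c .
\]
\end{proposition}

We also use one result from the literature on enhanced dissipation. Theorem~\ref{thm:mixing} implies
\begin{equation}\label{eq:ctsmix}
\|\Sol^0_{\tau,t}g\|_{H^{-1}}\lesssim e^{-c(t-\tau)}\|g\|_{H^1}
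\end{equation}
for all $\tau\le t$ and all mean-zero $g$. Coti Zelati, Delgadino, and Elgindi \cite{CZDE} proved that any uniformly Lipschitz, divergence-free field satisfying \eqref{eq:ctsmix} also satisfies
\begin{equation}\label{eq:enhanced}
\|\Sol^\kappa_{\tau,t}g\|_{L^2}\lesssim e^{-c(t-\tau)/|\log\kappa|^2}\|g\|_{L^2}
\end{equation}
for $0<\kappa\le1/2$ and mean-zero $g$.

\subsection{Proof of Theorem~\ref{thm:cumulative}}

The case $\kappa=0$ is Proposition~\ref{prop:inviscid}(b), and the case $\kappa\ge1/2$ follows from the energy identity and the Poincar\'e inequality. Let $0<\kappa<1/2$.

By Proposition~\ref{prop:inviscid}(b), every octave of $\rho^0_\infty(t)$ has mass $O(1)$. Choose $M$ supported in an annulus and equal to one on $\{1/2\le|\xi|\le1\}$. For $1\le N\le\kappa^{-1/2}$ we have $\sup_w\|M^\kappa(w,\cdot)-M\|_{C^3}\lesssim\kappa N^2$. Hence \eqref{eq:opbound} and Proposition~\ref{prop:diffusion} give
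\begin{equation}\label{eq:octavediff}
\|(\Pi_{\le N}-\Pi_{\le N/2})(\rho^\kappa_\infty-\rho^0_\infty)(t)\|_{L^2}\lesssim\kappa^c+\kappa N^2 .
\end{equation}
The masses of the two solutions in this octave therefore differ by $O(\kappa^c+\kappa N^2)$. Summing over octaves proves \eqref{eq:cumulative} for $N\le\kappa^{-1/2}$.

By \eqref{eq:enhanced}, $\|\rho^\kappa_\infty(t)\|_{L^2}\lesssim|\log\kappa|^2$. Using this above the frequency $\kappa^{-1/2}$ and \eqref{eq:octavediff} below it, we get $\|(\rho^\kappa_\infty-\rho^0_\infty)(t)\|_{H^{-1}}\lesssim\kappa^c$, possibly with a smaller $c$. Every $L^2$ solution satisfies
\begin{equation}\label{eq:energy}
\|\rho(1)\|_{L^2}^2-\|\rho(0)\|_{L^2}^2+2\kappa\int_0^1\|\nabla\rho\|_{L^2}^2\dee t=\mathcal I(\rho),
\end{equation}
where $\mathcal I(\rho)=2\int_0^1\langle\rho,F\rangle\dee t$ for a continuous source and $\mathcal I(\rho)=2\langle\rho(1),f\rangle-\|f\|_{L^2}^2$ for a pulsed one. Apply this to $\rho^0_p$ and let $p\to\infty$. Since $\rho^0_p(1)=\rho^0_{p+1}(0)$, \eqref{eq:GK} gives $\mathcal I(\rho^0_\infty)=\chi$. Therefore $\mathcal I(\rho^\kappa_\infty)=\chi+O(\kappa^c)$, which is \eqref{eq:dissipation}.

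Finally, $\|\nabla\Sol^\kappa_{\tau,t}g\|_{L^2}\le e^{2\alpha(t-\tau)}\|\nabla g\|_{L^2}$. With \eqref{eq:dissipation} and periodicity, this shows that $\kappa\|\nabla\rho^\kappa_\infty(t)\|_{L^2}^2\lesssim1$ for every $t$. Consequently
\begin{equation}\label{eq:tail}
\sum_{|k|>N}|\hat\rho^\kappa_\infty(t,k)|^2\lesssim(\kappa N^2)^{-1},
\end{equation}
which extends \eqref{eq:cumulative} to $N>\kappa^{-1/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:spectrum}}

Theorem~\ref{thm:cumulative} bounds the mass of each octave, so by uniform approximation we may assume that $\varphi$ is smooth and real. By polarization we may take $\varphi=M^2$, with $M\in C_c^\infty(\R^2\setminus\{0\})$ real and even.

Fix $B\ge1$. If $\kappa N^2>B^2$, then the sum and the integral in \eqref{eq:spectrum} are both $O(B^{-2})$, by \eqref{eq:tail} and the lower bound on $\theta_t$. If $\kappa N^2\le B^2$, then $\kappa\to0$ as $N\to\infty$. Proposition~\ref{prop:diffusion} then lets us replace the sum by $\|\Op_N(M^\kappa)\rho^0_\infty(t)\|_{L^2}^2$. The profile of $M^\kappa$ is
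\[
m_z(s)=M(e^s\omega_t(z))\exp\big(-4\pi^2\kappa N^2e^{2s}|\omega_t(z)|^2\theta_t(z)\big).
\]
As an element of $L^\infty(\T^2;C^3)$, it depends continuously on $(t,\kappa N^2)\in[0,1]\times[0,B^2]$. Proposition~\ref{prop:inviscid}(a) and the substitution $r=e^s|\omega_t|$ give \eqref{eq:spectrum} in this range. Now let $B\to\infty$.

For \eqref{eq:shell}, squeeze the indicator of $\{1<|\xi|\le R\}$ between continuous radial functions. \qed

\section{Exponential mixing for all $\alpha>2$}\label{sec:mixing}

We first show that the stable and unstable directions have bounded variation. This yields a rigidity statement, which gives weak mixing and later Theorem~\ref{thm:flux}. An anisotropic Sobolev norm then upgrades weak mixing to exponential mixing.

\subsection{Uniform hyperbolicity}\label{sec:hyp}

Define $q_j(z)\in\T$ by $T^nz=(q_{2n},q_{2n-1})$. Then
\[
q_{j+1}=q_{j-1}+\alpha b(q_j),\qquad j\in\Z .
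\]
During the time interval $[j/2,(j+1)/2)$, the coordinate of $X_t(z)$ on which $u$ depends is equal to $q_j$. Let $d_j=\dist(q_j,\frac12\Z)$. Since $T$ preserves area,
\begin{equation}\label{eq:dj}
|\{d_j\le r\}|\le4r .
\end{equation}
So the \emph{signs} $\sigma_j=b'(q_j)\in\{\pm1\}$ are defined almost everywhere. We call $(\sigma_j)_{j<0}$ the \emph{past} and $(\sigma_j)_{j\ge0}$ the \emph{future}.

The matrix $Du(t,X_t(z))$ depends only on $t$ and the signs. Call it $A^\sigma(t)$; this makes sense for an arbitrary sequence $\sigma$. Solutions of $\dot v=A^\sigma v$ satisfy $v(n)=(v_{2n},v_{2n-1})$, where
\begin{equation}\label{eq:linear}
v_{j+1}=v_{j-1}+\alpha\sigma_jv_j .
\end{equation}
Define $\mu>1$ by $\mu+\mu^{-1}=\alpha$. The maps $\Gamma_\pm(a)=1/(a\pm\alpha)$ send $[-\mu^{-1},\mu^{-1}]$ to two disjoint subintervals, with $|\Gamma_\pm'|\le\mu^{-2}$. Let $\CC$ be their limit Cantor set, and put
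\[
a^u=\lim_{n\to\infty}\Gamma_{\sigma_{-1}}\circ\dots\circ\Gamma_{\sigma_{-n}}(0),\qquad a^s=\lim_{n\to\infty}\Gamma_{-\sigma_0}\circ\dots\circ\Gamma_{-\sigma_n}(0).
\]
Then $a^u$ is a bijection from pasts onto $\CC$, and $a^s$ is a bijection from futures onto $\CC$. Let $e^u_t,e^s_t$ be the solutions of $\dot v=A^\sigma v$ with initial values
\[
e^u=(1,a^u),\qquad e^s=(a^s,1),
\]
and let $v^u,v^s$ be the corresponding solutions of \eqref{eq:linear}. All the ratios $v^u_{j-1}/v^u_j$ and $v^s_j/v^s_{j-1}$ belong to $\CC$, so their moduli lie in $[(\alpha+\mu^{-1})^{-1},\mu^{-1}]$. It follows that the lines spanned by $e^u_t$ and $e^s_t$ are uniformly transverse, and that $|e^u_t||e^s_t|\approx1$.

Let $(\eta_t,\omega_t)$ be the basis dual to $(e^u_t,e^s_t)$. Both vectors solve the adjoint equation, and
\begin{equation}\label{eq:dichotomy}
\omega_0=\frac{(-a^u,1)}{1-a^ua^s},\qquad|e^s_t||\omega_\tau|+|e^u_\tau||\eta_t|\lesssim\mu^{-2(t-\tau)}\quad(\tau\le t).
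\end{equation}
These are the vectors $\omega_t$ and $e^s_t$ used above. The substitution $j\mapsto-1-j$, $b\mapsto-b$ exchanges stable and unstable objects, so we prove symmetric statements only once.

By \eqref{eq:dj}, the sets
\[
\mathcal R_r=\{z:\ d_j(z)>r\mu^{-|j|}\text{ for all }j\in\Z\}
\]
have measure $1-O(r)$. If $z\in\mathcal R_r$ and $|\tau|\le r$, induction gives $q_j(z+\tau e^u)=q_j(z)+\tau v^u_j$ for $j<0$. So the points of this \emph{unstable segment} have the same past as $z$ and are backward asymptotic to $z$. The \emph{stable segment} $\{z+\tau e^s:|\tau|\le r\}$ has the corresponding forward properties.

\begin{lemma}\label{lem:BV}
The functions $a^u$ and $a^s$ belong to $BV(\T^2)$.
\end{lemma}

\begin{proof}
Let $J_j=1/|v^u_{-j}|\in[\mu^j,(2\alpha)^j]$. Since $|v^s_{-j}|\approx J_j$, the solution of \eqref{eq:linear} with $(v_0,v_{-1})=h$ satisfies $|v_{-j}|\le C_0|h|J_j$. Let $j\ge1$ be the first index with $d_{-j}(z)\le C_0|h|J_j(z)$. By induction, $z$ and $z+h$ have the same signs $\sigma_{-i}$ for $1\le i<j$. If there is no such index, then $a^u(z+h)=a^u(z)$.

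Let $v,v'$ be the unstable solutions at $z$ and $z+h$. Each shared step of \eqref{eq:linear} preserves the modulus of their Wronskian. Hence
\[
|a^u(z+h)-a^u(z)|=|v_{1-j}v'_{-j}-v_{-j}v'_{1-j}|\lesssim\mu^{-j}J_j(z)^{-1}.
\]
Split the range of $J_j$ into $O(j)$ dyadic intervals and apply \eqref{eq:dj} on each. This gives
\[
\|a^u(\cdot+h)-a^u\|_{L^1}\lesssim\sum_{j\ge1}\mu^{-j}\int J_j^{-1}\mathbf 1_{\{d_{-j}\le C_0|h|J_j\}}\dee z\lesssim|h|\sum_{j\ge1}j\mu^{-j}. \qedhere
\]
\end{proof}

\subsection{A commutator estimate}

Write $\|\cdot\|_{TV}$ for the total variation of a measure, and define
\[
\|g\|_{\mathrm u}=\|g\|_{L^\infty}+\|\dv(ge^u)\|_{TV},\qquad\|g\|_{\mathrm s}=\|g\|_{L^\infty}+\|\dv(ge^s)\|_{TV}.
\]
Both norms are lower semicontinuous under $L^1$ convergence. For Lipschitz $g$, Lemma~\ref{lem:BV} gives
\begin{equation}\label{eq:unorm}
\|g\|_{\mathrm u}\lesssim\|g\|_{L^\infty}+\|e^u\cdot\nabla g\|_{L^1}.
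\end{equation}
Since $|e^u\cdot\nabla\LL^ng|\lesssim\mu^{-2n}\|\nabla g\|_{L^\infty}$, we have $\|\LL^ng\|_{\mathrm u}\lesssim\|g\|_{W^{1,\infty}}$ for all $n\ge0$.

The next lemma says that the local frequencies of such functions point along $\omega_0(z)$. Its proof is the commutator argument of DiPerna and Lions \cite{DPL}.

\begin{lemma}\label{lem:comm}
If a symbol $M$ vanishes whenever $\xi\cdot e^u(z)=0$, then
\[
\|\Op_N(M)g\|_{L^1}\lesssim N^{-1}\|g\|_{\mathrm u},\qquad\|\Op_N(M)g\|_{L^2}\lesssim N^{-1/2}\|g\|_{\mathrm u}.
\]
The same holds with $e^s$ and $\|\cdot\|_{\mathrm s}$.
\end{lemma}

\begin{proof}
By Taylor's formula, $M/(\xi\cdot e^u(z))$ is a symbol. So the kernel of $M$ is $e^u(z)\cdot\nabla_hK_1(z,h)$, where $K_1$ is the kernel of a symbol. With $z'=z+h/N$,
\[
\Op_N(M)g(z)=\int\nabla_hK_1\cdot\big(e^u(z)-e^u(z')\big)g(z')\dee h+\int\nabla_hK_1\cdot(ge^u)(z')\dee h .
\]
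By Lemma~\ref{lem:BV}, the first term is $O(N^{-1}\|g\|_{L^\infty})$ in $L^1$. After an integration by parts, the second is $O(N^{-1}\|\dv(ge^u)\|_{TV})$ in $L^1$. The $L^2$ bound follows by interpolation with the $L^\infty$ bound \eqref{eq:opbound}.
\end{proof}

\subsection{Rigidity of eigenfunctions}

\begin{proposition}\label{prop:rigid}
The map $T$ is weakly mixing. Moreover, if $\phi$ is real and Lipschitz, and $\psi\in L^2$ satisfies $\psi=e^{i\phi}\LL\psi$, then $|\psi|$ is constant and $\psi$ is Lipschitz, with
\begin{equation}\label{eq:rigid}
\|\nabla\psi\|_{L^\infty}\le C_\alpha\|\nabla\phi\|_{L^\infty}\|\psi\|_{L^\infty}.
\end{equation}
\end{proposition}

\begin{proof}
The operator $V=e^{i\phi}\LL$ is unitary. Suppose first that $\psi$ is the orthogonal projection of a smooth function $g$ onto $\ker(V-1)$.

\textbf{Step 1} ($\psi\in BV$): We have $V^ng=\exp(i\sum_{j=0}^{n-1}\LL^j\phi)\LL^ng$. By \eqref{eq:unorm}, $\|V^ng\|_{\mathrm u}$ is bounded for $n\ge0$, and likewise $\|V^{-n}g\|_{\mathrm s}$ is bounded. By the mean ergodic theorem, both the forward and the backward Ces\`aro averages converge to $\psi$. Hence $\|\psi\|_{\mathrm u}+\|\psi\|_{\mathrm s}<\infty$.

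Let $\psi_N=\Op_N(M_0)\psi$, where $M_0\in C_c^\infty(\R^2)$ and $M_0(0)=1$. Apply Lemma~\ref{lem:comm} to the symbols $(\xi\cdot e^u)M_0$ and $(\xi\cdot e^s)M_0$. It shows that $e^u\cdot\nabla\psi_N$ and $e^s\cdot\nabla\psi_N$ are bounded in $L^1$. By transversality, $\psi\in BV$.

\textbf{Step 2} ($\psi$ is Lipschitz): Let $\mathfrak m=|D\psi|$. We claim that for every Borel set $E$,
\begin{equation}\label{eq:stretch}
c\mu^{2n}\mathfrak m(E)\le|D\LL^n\psi|(T^nE)+|D\LL^{-n}\psi|(T^{-n}E).
\end{equation}
Triangulate $\T^2$ so that $T^n$ and $T^{-n}$ are affine on each triangle, with linear parts $A_\pm$. Expanding $v$ in a basis $e^u,e^s$ shows that $|A_+v|+|A_-v|\ge c\mu^{2n}|v|$. In an open triangle, \eqref{eq:stretch} then follows from the chain rule, because $|A^{-\top}\xi|=|A\xi^\perp|$ when $\det A=1$. On an edge, $\mathfrak m$ is arclength times the modulus of the jump between the two traces of $\psi$. The homeomorphisms $T^{\pm n}$ preserve this jump and multiply arclength by $|A_\pm v|$, where $v$ is the unit tangent. Vertices carry no mass. This proves \eqref{eq:stretch}.

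Fix $n$ with $c\mu^{2n}\ge4$. We have $\LL^{\pm n}\psi=e^{i\phi_\pm}\psi$ with $\|\nabla\phi_\pm\|_{L^\infty}\le C_\alpha\|\nabla\phi\|_{L^\infty}$. So \eqref{eq:stretch} gives
\[
\mathfrak m(E)\le\tfrac14\mathfrak m(T^nE)+\tfrac14\mathfrak m(T^{-n}E)+C_\alpha\|\nabla\phi\|_{L^\infty}\|\psi\|_{L^\infty}|E| .
\]
Apply this to $T^{jn}E$, take the supremum over $j\in\Z$, and absorb the first two terms. This gives \eqref{eq:rigid}.

\textbf{Step 3} (Conclusion): For constant $\phi$, \eqref{eq:rigid} says that the projection of every smooth function onto every eigenspace of $\LL$ is constant. So $T$ is weakly mixing. For general $\phi$, ergodicity shows that the elements of $\ker(V-1)$ have constant modulus, and that this space has dimension at most one. Each of its elements is therefore the projection of a smooth function.
\end{proof}

\subsection{Anisotropic norm and proof of Theorem~\ref{thm:mixing}}

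We follow the general scheme of Baladi and Gou\"ezel \cite{BG}. It asks for a norm that the linear branches contract, and in which cutting along singularities is a bounded operation; see \cite{DL} for a geometric alternative. Our norm is built from the Cantor set $\CC$. With $\langle k\rangle=(1+|k|^2)^{1/2}$, let
\[
D(k)=\min_{a\in\CC}|ak_1+k_2|,\qquad\mathsf w(k)=\frac{\langle k\rangle}{(\langle k\rangle^{1/4}+D(k))^2}\approx\min\Big(\langle k\rangle^{1/2},\frac{\langle k\rangle}{D(k)^2}\Big).
\]

\begin{lemma}\label{lem:weight}\hfill
\begin{itemize}
\item[(a)] If $A$ is a value of $DT^n$ and $|k|\ge\|A\|$, then $\mathsf w(A^{-\top}k)\lesssim\mu^{-n}\mathsf w(k)$.
\item[(b)] For small $\epsilon>0$, multiplication by the indicator of a half-plane is bounded in the norm $\|\mathsf w^\epsilon\hat g\|_{L^2(\R^2)}$, uniformly over all half-planes.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $k'=A^{-\top}k$ and $\Lambda=\|A\|\gtrsim\mu^{2n}$. Let $a'\in\CC$ attain the minimum in $D(k')$. Extend the word $\sigma_0,\dots,\sigma_{2n-1}$ defining $A$ by the future that encodes $a'$, and by an arbitrary past. Then $Ae^s=v^s_{2n-1}(a',1)$ and $Ae^u=v^u_{2n}(1,a'')$, where $a''\in\CC$ and $|v^u_{2n}|\approx|v^s_{2n-1}|^{-1}\approx\Lambda$. Pairing these vectors with $k'$ gives
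\[
D(k')\gtrsim\Lambda D(k),\qquad|k'|\lesssim D(k')+|k|/\Lambda .
\]
If $D(k')\le|k|/\Lambda$, then $\langle k'\rangle\lesssim\langle k\rangle/\Lambda$, and so $\mathsf w(k')\lesssim\Lambda^{-1/2}\mathsf w(k)$. Otherwise $D(k')\ge1$ and $\langle k'\rangle\lesssim D(k')$. Then
\[
\mathsf w(k')\lesssim D(k')^{-1}\lesssim\min\big(1,(\Lambda D(k))^{-1}\big)\lesssim\Lambda^{-1/2}\mathsf w(k),
\]
where the last step uses $|k|\ge\Lambda$ and $D(k)\lesssim|k|$.

(b) The set $\CC$ misses $(-\frac1{2\alpha},\frac1{2\alpha})$, and compositions of $\Gamma_\pm$ have bounded distortion. Hence every interval $J$ contains a subinterval of length $c|J|$ disjoint from $\CC$. Iterating this gives
\[
|\{a\in J:\dist(a,\CC)<\delta|J|\}|\lesssim\delta^c|J|,
\]
and so $\log\dist(\cdot,\CC)\in BMO(\R)$.

Now $D(k)=|k_1|\dist(-k_2/k_1,\CC)$. Along a line in $\R^2$, the function $k_1$ is affine, and $k_2/k_1$ is a M\"obius function or a constant. M\"obius changes of variable are uniformly bounded on $BMO(\R)$, and the maximum of two $BMO$ functions is in $BMO$. It follows that $\log\mathsf w$ is in $BMO$ on every line, with a uniform bound. (On lines where $k_1$ or $D$ vanishes identically this is immediate.) By the John--Nirenberg inequality, for small $\epsilon$ the function $\mathsf w^{2\epsilon}$ is an $A_2$ weight on every line, uniformly.

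On the Fourier side, multiplication by the indicator of a half-plane is, up to modulations, a combination of the identity and the Hilbert transform along the normal lines. The Hilbert transform is bounded on $L^2$ with an $A_2$ weight, so Fubini's theorem completes the proof. The facts on $BMO$ and $A_2$ used here are in \cite[Chapter VI]{Gar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
Fix $\epsilon<1$ as in Lemma~\ref{lem:weight}. Let $\BB$ be the Hilbert space of distributions on $\T^2$ with norm $\|g\|_\BB=\|\mathsf w^\epsilon\hat g\|_{\ell^2}$. Then $H^\epsilon\subset\BB\subset H^{-\epsilon}$. Since $D$ is Lipschitz,
\[
|\mathsf w^\epsilon(k+k')-\mathsf w^\epsilon(k)|\lesssim\mathsf w^\epsilon(k)\langle k\rangle^{-1/4}\langle k'\rangle^4 .
\]
By Young's inequality this has two consequences. First, the commutator of the Fourier multiplier $\mathsf w^\epsilon$ with a smooth function is compact from $\BB$ to $L^2$. Second, for functions supported in a disc of radius $1/4$, the norm of $\BB$ is equivalent to the norm in Lemma~\ref{lem:weight}(b).

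Fix $n$. Near any given point, each composition of the shears is a piecewise linear homeomorphism that is positively homogeneous about that point. So each set $\{q_j\in\frac12\Z\}$, $0\le j<2n$, is locally empty or a union of two rays. After adding the four coordinate rays, a neighborhood of the point is divided into at most $4n+4$ convex sectors on which $T^n$ is affine.

Choose a smooth partition of unity $\{\phi_i\}$ on a fine grid, so that each point lies in at most four supports. We require that each support lies in one of the above neighborhoods, and that it and its image under $T^n$ have diameter less than $1/4$. Cut $\phi_ig$ into sectors, each an intersection of two half-planes, and apply Lemma~\ref{lem:weight}. This shows that $g\mapsto\LL^n(\phi_ig)$ is bounded on $\BB$. In particular, $\LL$ is bounded on $\BB$.

Now let $g$ run through a sequence tending weakly to zero in $\BB$. The frequencies $|k|<\|A\|$ then contribute $o(1)$ for each sector, so
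\[
\|\LL^n(\phi_ig)\|_\BB\le Cn\mu^{-\epsilon n}\|\phi_ig\|_\BB+o(1),
\]
with $C$ independent of $n$. Since $T^n$ is a homeomorphism, there are smooth functions $\psi_i$ equal to one near $T^n(\supp\phi_i)$, with $\sum\psi_i^2\le4$. Write $\LL^ng=\sum\psi_i\LL^n(\phi_ig)$. Compactness of the commutators gives
\[
\|\LL^ng\|_\BB^2\le4\sum_i\|\LL^n(\phi_ig)\|_\BB^2+o(1),\qquad\sum_i\|\phi_ig\|_\BB^2\le\|g\|_\BB^2+o(1).
\]
For large $n$ we conclude that $\|\LL^ng\|_\BB\le\frac12\|g\|_\BB+o(1)$. Hence $\LL^n(1-\Pi_{\le N})$ is a strict contraction for large $N$. The resolvent of $\LL$ on the mean-zero subspace of $\BB$ is therefore meromorphic near $\{|\zeta|\ge1\}$.

Let $g,g'$ be mean-zero trigonometric polynomials. For $|\zeta|>1$, the function $\langle(\zeta-\LL)^{-1}g,g'\rangle$ agrees with its $L^2$ counterpart, so it is holomorphic there. By weak mixing and the spectral theorem, it is $o((|\zeta|-1)^{-1})$ as $\zeta$ approaches the unit circle radially. By density, the resolvent has no pole in $\{|\zeta|\ge1\}$, and the spectral radius is less than one. This proves the theorem for $\beta\ge\epsilon$. Interpolation with $L^2$ gives the remaining cases.
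\end{proof}

\subsection{Proof of Theorem~\ref{thm:flux}}

Write $\rho=\rho^0_\infty(0)$, so that $\rho=\LL\rho+f$. The integral in (4) equals $\sum_{j=1}^nf(T^jz)$.

The implication (1)$\Rightarrow$(2) follows from \eqref{eq:GK}. If (2) holds, apply Proposition~\ref{prop:rigid} with $\psi=e^{i\varepsilon\rho}$ and $\phi=\varepsilon f$. The functions $(e^{i\varepsilon\rho}-1)/(i\varepsilon)$ are then uniformly Lipschitz, and they converge to $\rho$ as $\varepsilon\to0$. This gives (3). Summing $f=\rho-\LL\rho$ over a periodic orbit shows that (3) implies (4).

For (4)$\Rightarrow$(1) we use a closing argument, as in Liv\v sic's theorem \cite{Liv}. Choose $E\subset\mathcal R_r$ of positive measure, with diameter a sufficiently small multiple of $r$. Suppose that $z,T^nz\in E$ with $n$ large, and let $h$ be the short vector from $z$ to $T^nz$. The vectors $e^s(z)$ and $e^u(T^nz)$ are uniformly transverse. So there are $c_1,c_2=O(|h|)$ such that
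\[
v(t)=c_1e^s_t+c_2e^u_t/v^u_{2n}
\]
satisfies $v(0)-v(n)=h$. For $0\le j<2n$ we have $|v_j|\le C|h|(\mu^{-j}+\mu^{j-2n})<d_j(z)$. Hence $z+v(0)$ has period $n$, and its orbit is $T^jz+v(j)$. By (4), $|\sum_{j=1}^nf(T^jz)|\le C$.

Let $V=e^{i\varepsilon f}\LL$ with $\varepsilon$ small. The last bound shows that
\[
\operatorname{Re}\langle V^n\mathbf 1_E,\mathbf 1_E\rangle\ge\tfrac12|E\cap T^{-n}E|
\]
for large $n$. By the mean ergodic theorem, $V$ has a nonzero invariant vector $\psi$. By Proposition~\ref{prop:rigid} we may take $|\psi|=1$, and then $\|\nabla\psi\|_{L^\infty}\lesssim\varepsilon$. Thus $\psi=e^{i\varepsilon g}$ for a real Lipschitz function $g$. The function $g-\LL g-f$ is continuous, has mean zero, and takes values in $2\pi\varepsilon^{-1}\Z$, so it vanishes. Then $\rho^0_p(0)=g-\LL^pg$ is bounded, and $\chi=0$.

The first condition in \eqref{eq:criteria} violates (4) at the stagnation point $(\frac12,\frac12)$. For the second, suppose that $\chi=0$. Write $T=T_2\circ T_1$ as the composition of the two shears, and let $G=\rho\circ T_1^{-1}$. Then $G$ is Lipschitz and $f=G\circ T_1-G\circ T_2^{-1}$. Almost everywhere,
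\[
\partial_xf=(G_x\pm\alpha G_y)\circ T_1-G_x\circ T_2^{-1},\qquad\partial_yf=G_y\circ T_1-(G_y\pm\alpha G_x)\circ T_2^{-1}.
\]
So $L=\max(\|G_x\|_{L^\infty},\|G_y\|_{L^\infty})$ satisfies $(\alpha-2)L\le\|\nabla f\|_{L^\infty}$. Since $\|f\|_{L^\infty}\le\max G-\min G\le L$, the second condition fails. \qed

\section{The inviscid spectrum}\label{sec:inviscid}

In this section we prove Proposition~\ref{prop:inviscid}. We drop the superscript $\kappa=0$.

\subsection{Discussion of the proof}

Let
\[
\ell=-\log|v^s_1|=-\log|1+\alpha\sigma_0a^s|,\qquad\ell_n=\sum_{j=0}^{n-1}\ell\circ T^j .
\]
The function $\ell$ depends only on the future. It belongs to $BV$, takes values in $[2\log\mu,2\log(2\alpha)]$, and has integral $\lambda$. Since $\omega_1(z)=\pm e^{\ell(z)}\omega_0(Tz)$, a wave packet at $z$ with wave vector $\pm e^s\omega_0(z)$ evolves under the map
\[
\TT(z,s)=(Tz,s+\ell(z)).
\]
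This map preserves Lebesgue measure on $\T^2\times\R$. Each set $Y_S=\{S-\ell(z)\le s<S\}$ is a fundamental domain for it, of measure $\lambda$. We write $Y=Y_0$.

We show that the amplitudes of the wave packets of $\rho_\infty$ are almost $\TT$-invariant at high frequency, and that their energy in a fundamental domain is asymptotically $\chi$. We then show that translation in $s$ is mixing on the quotient by $\TT$. This spreads the energy with uniform density $\chi/\lambda$. Interference between different injection times is never estimated term by term, which is why $\alpha$ need not be large.

\subsection{Transport of wave packets}

\begin{lemma}\label{lem:transport}
Let $t\in[0,1]$, and let $M,M'$ be symbols with $M(\cdot,0)=0$ and
\[
M(X_t(z),r\omega_t(z))=M'(z,r\omega_0(z))\qquad\text{for all }r\in\R .
\]
Then, uniformly in $p\in\N\cup\{\infty\}$,
\[
\|(\Op_N(M)\rho_p(t))\circ X_t-\Op_N(M')\rho_p(0)\|_{L^2}\lesssim N^{-1/4},
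\]
and each of the two terms is $O(\log 2N)$ in $L^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:ctsmix}, replacing $p$ by $\min(p,\lceil C\log2N\rceil)$ changes both terms by $O(N^{-1})$. After this replacement, $g=\rho_p(0)$ satisfies $\|g\|_{\mathrm u}\lesssim\log2N$. The function $\rho_p(t)-g\circ X_t^{-1}$ is uniformly Lipschitz. The kernel $K$ of $M$ has integral zero, so this function contributes $O(N^{-1})$.

The map $X_t^{-1}$ is locally affine off a bounded number of segments of bounded length. Therefore
\[
X_t^{-1}(X_t(z)+h/N)=z+DX_t(z)^{-1}h/N
\]
for $z$ outside a set of measure $O(|h|/N)$. Up to an $L^2$ error $O(N^{-1/2}\log2N)$, the first term is thus
\[
\int K(X_t(z),h)\,g(z+DX_t(z)^{-1}h/N)\dee h=\Op_N(M'')g(z),
\]
where $M''(z,\xi)=M(X_t(z),DX_t(z)^{-\top}\xi)$. Since $\omega_t=DX_t^{-\top}\omega_0$, the symbol $M''-M'$ vanishes on $\{\xi\cdot e^u(z)=0\}$. Lemma~\ref{lem:comm} and \eqref{eq:opbound} complete the proof.
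\end{proof}

For real $m\in C_c^\infty(\R)$, define the amplitudes
\[
Q_p(z,s)=\sum_{k\ne0}m\Big(\log\frac{|k|}{|\omega_0(z)|}-s\Big)\hat\rho_p(0,k)e^{2\pi ik\cdot z},\qquad Q=Q_\infty .
\]
They are real, they are locally bounded uniformly in $p$, and they vanish for $s\le-C$.

\begin{lemma}\label{lem:profile}
There is a $\TT$-invariant function $Q_*$ such that
\[
\|Q-Q_*\|_{L^2(\{s\ge S\})}\lesssim e^{-S/4}\quad(S\ge0),\qquad\int_YQ_*^2=\chi\|m\|_{L^2}^2 .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:transport} with $t=1$, $N=e^s$, and
\[
M'(z,\xi)=m\Big(\log\frac{|\xi|}{|\omega_0(z)|}\Big),\qquad M(Tz,\xi)=m\Big(\log\frac{|\xi|}{|\omega_1(z)|}\Big).
\]
For $s\ge0$ and uniformly in $p$, it gives
\begin{equation}\label{eq:almostinv}
\|(Q_{p+1}\circ\TT-Q_p)(\cdot,s)\|_{L^2}\lesssim e^{-s/4},\qquad\|Q_p(\cdot,s)\|_{L^2}\lesssim1+s .
\end{equation}
The map $\TT$ preserves measure and increases $s$ by at least $2\log\mu$. So the series
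\[
Q_*=Q+\sum_{j\ge0}(Q\circ\TT-Q)\circ\TT^j
\]
converges geometrically. Its sum is invariant and satisfies the first claim.

For the second claim, a change of variables gives
\[
\int_{Y_S}Q^2=\int_{\{s<S\}}Q^2-\int_{\{s+\ell<S\}}Q^2=\int_{\{s+\ell<S\}}(Q^2\circ\TT-Q^2).
\]
Let $S\to\infty$. The left side tends to $\int_YQ_*^2$. By \eqref{eq:almostinv} and dominated convergence in $s$, the limit of the right side is
\[
\int_{\T^2\times\R}(Q^2\circ\TT-Q^2)=\lim_{p\to\infty}\int_{\T^2\times\R}(Q_{p+1}^2\circ\TT-Q_p^2).
\]
For finite $p$, translating $s$ by $\log|\omega_0(z)|$ and using Plancherel's theorem gives $\int Q_p^2=\|m\|_{L^2}^2\|\rho_p(0)\|_{L^2}^2$. By \eqref{eq:GK}, the limit is $\chi\|m\|_{L^2}^2$.
\end{proof}

A slab $\{|s-S|\le C\}$ meets each $\TT$-orbit a bounded number of times. So the integral of $Q^2$ over such a slab is bounded independently of $S$. By Plancherel's theorem, this proves
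\begin{equation}\label{eq:besov}
\sum_{N\le|k|\le2N}|\hat\rho_\infty(t,k)|^2\lesssim1
\end{equation}
for $t=0$. Lemma~\ref{lem:transport} and \eqref{eq:opbound} extend the bound to all $t$.

\subsection{Mixing in the frequency variable}

The next lemma is the Hopf argument for mixing, in the form given by Babillot \cite{Bab} and Coud\`ene \cite{Cou}. As in \cite{Bab}, periodic behavior is excluded by a cross-ratio.

\begin{lemma}\label{lem:suspension}
Let $G$ be $\TT$-invariant and integrable on $Y$. Let $\phi$ be bounded and compactly supported in $\T^2\times\R$. Then
\[
\lim_{S\to\infty}\int\phi(z,s)G(z,s+S)\dee z\dee s=\frac1\lambda\int_YG\,\int\phi .
\]
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of invariant functions with the $L^2(Y)$ norm. The translations $U_SG(z,s)=G(z,s+S)$ are unitary on $\mathcal H$. The function $\sum_n\phi\circ\TT^n$ is bounded. So by density it suffices to prove that $U_SG\to0$ weakly when $G\in\mathcal H$ is orthogonal to the constants.

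\textbf{Step 1} (Weak limits): Write $z\sim_sz'$ if $z$ and $z'$ have the same future and are forward asymptotic. Define $z\sim_uz'$ in the same way using the past. If $z\sim_sz'$, then $(z,s)$ and $(z',s)$ are forward asymptotic under $\TT$. Let $\gamma=\log(1-a^ua^s)$. Conservation of area gives
\[
\ell_n(T^{-n}z)=\log|v^s_{-2n-1}|=\gamma(z)-\gamma(T^{-n}z)-\log|v^u_{-2n}| .
\]
If $z\sim_uz'$, then $v^u_{-2n}$ is the same at both points and $\gamma(T^{-n}z)-\gamma(T^{-n}z')\to0$. So $(z,s+\gamma(z))$ and $(z',s+\gamma(z'))$ are backward asymptotic.

Let $I^s$ consist of those $G\in\mathcal H$ with $G(z,\cdot)=G(z',\cdot)$ for all $z\sim_sz'$ outside some null set. Define $I^u$ similarly, by the condition $G(z,\cdot+\gamma(z))=G(z',\cdot+\gamma(z'))$ for $z\sim_uz'$. Both are closed subspaces, invariant under $U_S$.

The functions $G=\sum_ng\circ\TT^n$ with $g\in C_c(\T^2\times\R)$ are dense in $\mathcal H$. For such $G$ and $z\sim_sz'$, the difference $U_SG(z,\cdot)-U_SG(z',\cdot)$ tends to zero locally uniformly as $S\to-\infty$. By Mazur's lemma, every weak limit point of $U_SG$ as $S\to-\infty$ lies in $I^s$. By density, $\langle U_SG,G'\rangle\to0$ as $S\to-\infty$ for all $G,G'\perp I^s$. Exchanging $G$ and $G'$ gives the same limit as $S\to+\infty$. The same reasoning applies to $I^u$. Hence $U_S\to0$ weakly on the closed span of $(I^s)^\perp$ and $(I^u)^\perp$, which is $(I^s\cap I^u)^\perp$. It remains to show that every $G\in I^s\cap I^u$ is constant.

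\textbf{Step 2} (Quadrilaterals): Fix small $r,\varepsilon>0$. Choose a compact set $E\subset\mathcal R_r$ of positive measure that avoids the exceptional null sets of $G$ and lies in a square of side $\varepsilon r$. On $E$ we have $|a^u(z)-a^u(z')|\le2|z-z'|/r$. Otherwise the two unstable segments would meet, forcing the pasts, and hence the slopes, to agree. The same bound holds for $a^s$.

In coordinates $(x,y)$ centered in the square, define
\[
\pi(z)=\big(y-a^u(z)x,\ x-a^s(z)y\big).
\]
This map differs from a uniformly invertible linear map by a map with Lipschitz constant $O(\varepsilon)$. So it is bi-Lipschitz on $E$. Points with equal first coordinates have intersecting unstable segments, and points with equal second coordinates have intersecting stable segments.

Almost every point of $\pi(E)$ is a density point of $\pi(E)$, and of its horizontal and vertical sections. So for almost every $z_{00}\in E$, every neighborhood of $z_{00}$ contains a positive-measure set of points $z_{11}\in E$ for which there are $z_{01},z_{10}\in E$ with
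\[
z_{00}\sim_uz_{01}\sim_sz_{11}\sim_uz_{10}\sim_sz_{00}.
\]

\textbf{Step 3} (Small periods): Going around this quadrilateral shows that $G(z_{00},\cdot)$ is invariant under translation by
\[
\gamma(z_{00})-\gamma(z_{01})+\gamma(z_{11})-\gamma(z_{10})=\log\Big(1-\frac{(a^u_0-a^u_1)(a^s_0-a^s_1)}{(1-a^u_0a^s_1)(1-a^u_1a^s_0)}\Big),
\]
where $a^u_i,a^s_i$ are the slopes at $z_{ii}$. A level set $Z$ of $a^s$ is null, because $|\int_Z\sigma_0\circ T^n|=|Z|$ for $n\ge0$, while this integral tends to zero by mixing. The same holds for $a^u$. So $G(z_{00},\cdot)$ has arbitrarily small nonzero periods, and is constant. The set of $z$ for which $G(z,\cdot)$ is constant is $T$-invariant, as is the value of the constant. By ergodicity, $G$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inviscid}(a)]
By \eqref{eq:besov} and \eqref{eq:opbound}, $Q(\cdot,s)$ and $\partial_sQ(\cdot,s)$ are bounded in $L^2(\T^2)$. Let $E\subset\T^2$ be measurable. Apply Lemma~\ref{lem:suspension} with $G=Q_*^2$ and $\phi=\varepsilon^{-1}\mathbf 1_{E\times[0,\varepsilon]}$, use Lemma~\ref{lem:profile}, and then let $\varepsilon\to0$. We obtain
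\begin{equation}\label{eq:equidist}
\lim_{S\to\infty}\int_EQ(z,S)^2\dee z=\frac\chi\lambda\,|E|\,\|m\|_{L^2}^2 .
\end{equation}

Now let $M$ have profile $m_z$, and put $M'(z,\xi)=m_z(\log(|\xi|/|\omega_0(z)|))$. Since $M$ is even, Lemma~\ref{lem:transport} reduces the claim to the same limit for $\|\Op_N(M')\rho_\infty(0)\|_{L^2}^2$. If $z\mapsto m_z$ takes finitely many values, that limit follows from \eqref{eq:equidist}.

By \eqref{eq:opbound} and \eqref{eq:besov}, the norm $\|\Op_N(M')\rho_\infty(0)\|_{L^2}$ is a Lipschitz function of the profile in $L^\infty(\T^2;C^3)$, uniformly in $N$. The functions $m_z$ are bounded in $C^4$ and have a common compact support, so they form a precompact subset of $C^3$. Hence the profile is a uniform limit of finitely valued ones, and the limit holds in general. The same Lipschitz bound gives uniformity on compact families.
\end{proof}

\subsection{The bounded remainder}

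Part (a) only gives the cumulative law with error $o(\log N)$. For an error $O(1)$ we need decay of correlations against rough functions of the future.

\begin{lemma}\label{lem:future}
If $g$ is Lipschitz with mean zero, and $\psi$ is a bounded measurable function of the future, then
\[
|\langle\LL^ng,\psi\rangle|\lesssim e^{-cn}\|g\|_{W^{1,\infty}}\|\psi\|_{L^\infty},\qquad n\ge0 .
\]
\end{lemma}

\begin{proof}
Assume $|\psi|\le1$. We claim that $\|\psi\|_{\mathrm s}\lesssim1$. By martingale convergence and lower semicontinuity, we may suppose that $\psi=\Psi(\sigma_0,\dots,\sigma_p)$ with $|\Psi|\le1$. Extend $\Psi$ multilinearly to $[-1,1]^{p+1}$. The extension and its first partial derivatives are bounded by one. Now replace each $\sigma_j=b'(q_j)$ by $b_\varepsilon'(q_j)$, where $b_\varepsilon$ is a mollification of $b$. The resulting functions $\psi_\varepsilon$ converge to $\psi$ in $L^1$, and
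\[
\|e^s\cdot\nabla\psi_\varepsilon\|_{L^1}\le\sum_{j=0}^p\int|v^s_j||b_\varepsilon''(q_j)|\dee z\le4\sum_{j\ge0}\mu^{-j}.
\]
The claim follows from the stable version of \eqref{eq:unorm}.

Choose $M\in C_c^\infty(\R^2)$ equal to one on $\{1\le|\xi|\le2,\ |\xi_1|\ge|\xi_2|\}$ and equal to zero on $\{|\xi_1|\le|\xi_2|/\mu\}$. Apply Lemma~\ref{lem:comm} and sum over octaves. The part of $\LL^ng$ with frequencies in $\{|k|>N,\ |k_1|\ge|k_2|\}$ is then $O(N^{-1/2}\|g\|_{W^{1,\infty}})$ in $L^2$. Symmetrically, the part of $\psi$ in $\{|k|>N,\ |k_2|\ge|k_1|\}$ is $O(N^{-1/2})$. Using Theorem~\ref{thm:mixing} for $|k|\le N$, we find
\[
|\langle\LL^ng,\psi\rangle|\lesssim(Ne^{-cn}+N^{-1/2})\|g\|_{W^{1,\infty}}.
\]
Take $N=e^{cn/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inviscid}(b)]
\textbf{Step 1} (Reduction to a covariance): Fix $m$ with $\|m\|_{L^2}=1$, and let
\[
\widetilde Q_t(z,s)=\sum_{k\ne0}m(\log|k|-s)\hat\rho_\infty(t,k)e^{2\pi ik\cdot z},\qquad S=\log N .
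\]
By Plancherel's theorem and \eqref{eq:besov},
\[
\|\Pi_{\le N}\rho_\infty(t)\|_{L^2}^2=\int_0^S\|\widetilde Q_t(\cdot,s)\|_{L^2}^2\dee s+O(1).
\]
By Lemma~\ref{lem:transport}, $\widetilde Q_t(X_t(z),s)$ and $Q(z,s-\log|\omega_t(z)|)$ differ by $O(e^{-s/4})$ in $L^2(\mathrm dz)$. A bounded shift in $s$ changes the integral by $O(1)$. By Lemma~\ref{lem:profile}, so does replacing $Q$ with $Q_*$. It therefore suffices to bound the integral of $Q_*^2-\chi/\lambda$ over $\{0\le s<S\}$.

Define
\[
g(z)=\int_{-\ell(z)}^0\Big(Q_*(z,s)^2-\frac\chi\lambda\Big)\dee s,\qquad n_S(z)=\#\{j\ge1:\ell_j(z)<S\}.
\]
Lemma~\ref{lem:profile} gives $\int g=0$. The orbit of $(z,s)\in Y$ meets $\{0\le s<S\}$ in $n_S(z)+O(1)$ points. So we must show that $\int g\,n_S=O(1)$.

\textbf{Step 2} (Approximation of $g$): Define $g_p$ like $g$, with $Q\circ\TT^p$ in place of $Q_*$. The fundamental domain $\TT^pY$ lies in $\{s\ge cp-C\}$, so $\|g-g_p\|_{L^1}\lesssim e^{-cp}$ by Lemma~\ref{lem:profile}.

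We have $Q(z,s)=\widetilde Q_0(z,s+\log|\omega_0(z)|)$, and $\widetilde Q_0$ has $C^1$ norm $O(e^{Cp})$ on the relevant range $s\le Cp$. So $g_p$ is an $O(e^{Cp})$-Lipschitz function of $T^pz$, $\ell$, $\ell_p$, and $\log|\omega_0|\circ T^p$. Composition with the bi-Lipschitz map $T$ is bounded on $BV$. Lemma~\ref{lem:BV} thus gives $\|g_p\|_{BV}\lesssim e^{Cp}$. Mollifying and subtracting the mean, we obtain mean-zero functions $\tilde g_p$ with
\[
\|g-\tilde g_p\|_{L^1}\lesssim e^{-cp},\qquad\|\tilde g_p\|_{W^{1,\infty}}\lesssim e^{Cp}.
\]
Take $p$ to be a small multiple of $j$, and apply Lemma~\ref{lem:future}. For every bounded function $\psi$ of the future,
\begin{equation}\label{eq:gdecay}
\Big|\int g\;\psi\circ T^j\Big|\lesssim e^{-cj}\|\psi\|_{L^\infty}.
\end{equation}

\textbf{Step 3} (Telescoping): The function $\psi_S=n_S-n_S\circ T$ depends only on the future. It is bounded independently of $S$, because $\ell_j\circ T=\ell_{j+1}-\ell$ and $\ell\approx1$. For fixed $S$, \eqref{eq:gdecay} gives $\int g\;n_S\circ T^j\to0$. Hence
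\[
\int g\,n_S=\sum_{j\ge0}\int g\;\psi_S\circ T^j=O(1). \qedhere
\]
\end{proof}

\section{Positive diffusivity}\label{sec:diffusion}

We now prove Proposition~\ref{prop:diffusion}. The idea is that most noisy trajectories shadow deterministic ones. Because $u$ is piecewise affine, the shadowing correspondence is a piecewise translation by an explicit Gaussian vector.

We may assume that $\kappa$ is small. Let $P=\lceil|\log\kappa|^4\rceil$. By \eqref{eq:ctsmix} and \eqref{eq:enhanced}, replacing $\rho^\kappa_\infty,\rho^0_\infty$ by $\rho^\kappa_P,\rho^0_P$ changes both terms in the proposition by $O(\kappa)$ in $L^2$. Both terms are then $O(P)$ in $L^\infty$. So it suffices to bound their difference in $L^1$ by a positive power of $\kappa$. Write $g=\rho^0_P(t)$.

\subsection{Shadowing of stochastic trajectories}

Let $\mathsf B$ be a standard planar Brownian motion. Set $W_\tau=\sqrt{2\kappa}\,\mathsf B_{t-\tau}$ for $\tau\in[-P,t]$, and extend $W$ continuously by constants. Let $Z_\tau(w)$ be the pathwise solution of
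\begin{equation}\label{eq:SDE}
\mathrm dZ_\tau=u(\tau,Z_\tau)\dee\tau+\mathrm dW_\tau,\qquad Z_t=w .
\end{equation}
The Feynman--Kac formula gives
\[
\rho^\kappa_P(t)=\E g^W,\qquad g^W(w)=\int_{(-P,t]}F(\tau,Z_\tau(w))\dee\nu(\tau).
\]

For $w=X_t(z)$, let $\sigma'(w)$ be the sequence that agrees with the signs of $z$ for $-2P\le j<2P$ and equals $+1$ elsewhere. It takes finitely many values. Using the vectors of Section~\ref{sec:hyp} associated with $\sigma'(w)$, define
\[
\Delta_\tau(w)=e^s_\tau\int_{-\infty}^\tau\omega\cdot\mathrm dW-e^u_\tau\int_\tau^\infty\eta\cdot\mathrm dW .
\]
Since $e^s_\tau\otimes\omega_\tau+e^u_\tau\otimes\eta_\tau$ is the identity, $\mathrm d\Delta=A^{\sigma'}\Delta\dee\tau+\mathrm dW$. Integration by parts and \eqref{eq:dichotomy} give $\sup|\Delta|\lesssim\sup|W|$. Outside an event of probability $O(e^{-cP})$ we have $\sup_{[0,P+1]}|\mathsf B|\le P$. For such paths,
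\[
\sup_{\tau,w}|\Delta_\tau(w)|\le\delta:=C\sqrt\kappa\,P .
\]
Fix such a path, and let
\[
\Omega=X_t\big(\{z:\ d_j(z)>2\delta\text{ for }-2P\le j<2P\}\big).
\]
By \eqref{eq:dj}, the complement of $\Omega$ has measure $O(P\delta)$.

Let $w=X_t(z)\in\Omega$. For $-P\le\tau<P$, the field $u(\tau,\cdot)$ is affine on the $\delta$-ball around $X_\tau(z)$. So $X_\tau(z)+\Delta_\tau(w)$ solves the differential equation in \eqref{eq:SDE}. With $\Theta(w)=w+\Delta_t(w)$, this says that
\[
Z_\tau(\Theta(w))=X_\tau(z)+\Delta_\tau(w),\qquad|\tau|\le P .
\]
In particular, $|g^W\circ\Theta-g|\lesssim P\delta$ on $\Omega$.

The map $\Theta$ is injective on $\Omega$. Indeed, if $\Theta(w)=\Theta(w')$, the two deterministic trajectories stay within $2\delta$ of each other for $|\tau|\le P$. Then $\sigma'(w)=\sigma'(w')$, so $\Delta_t(w)=\Delta_t(w')$ and $w=w'$. Being an injective piecewise translation, $\Theta$ preserves measure from $\Omega$ onto its image. The complement of that image therefore also has measure $O(P\delta)$.

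Let $K$ be the kernel of $M$. Change variables by $\Theta$ in the convolution defining $\Op_N(M)g^W$. Since $|g|+|g^W|\lesssim P$, we obtain
\begin{equation}\label{eq:change}
\Op_N(M)g^W(w)=\int_{\R^2}K\big(h+N\Delta_t(w+h/N)\big)\,g(w+h/N)\dee h+O(P^2\delta),
\end{equation}
with the error measured in $L^1(\mathrm dw)$. On the exceptional event, both the left side and the integral are $O(P)$ in $L^1$.

\subsection{Averaging over the noise}

For fixed $w$, the vector $\Delta_t(w)=e^s_t\int_{-P}^t\omega\cdot\mathrm dW$ is a centered Gaussian. Write its covariance as $2\kappa\Sigma'(w)$. For a nonnegative symmetric matrix $\Sigma$, let $K_\Sigma$ be the kernel of $M(\xi)\exp(-4\pi^2\kappa N^2\xi\cdot\Sigma\xi)$. Taking expectations in \eqref{eq:change} gives, in $L^1$,
\[
\Op_N(M)\rho^\kappa_P(t)(w)=\int K_{\Sigma'(w+h/N)}(h)\,g(w+h/N)\dee h+O(P^3\sqrt\kappa).
\]
The function $\Op_N(M^\kappa)g(w)$ is the same integral with $\Sigma_t(w)$ in place of $\Sigma'(w+h/N)$. It remains to compare these two matrices.

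Suppose that two sign sequences agree for $-2p\le j<2p$. Their slopes $a^u,a^s$ differ by $O(\mu^{-4p})$. So their vectors $e^s_\tau,\omega_\tau$ differ by $O(\mu^{-4p}e^{2\alpha|\tau|})$ for $|\tau|\le p$. Use this when $|\tau|$ is at most a small multiple of $p$, and use \eqref{eq:dichotomy} for earlier times. The corresponding matrices \eqref{eq:Sigma} then differ by $O(e^{-cp})$.

This has two consequences. First, $\Sigma'=\Sigma_t+O(e^{-cP})$. Second, by \eqref{eq:dj} the trajectories through $w$ and $w+h$ at time $t$ share these signs, except for $w$ in a set of measure $O(e^{Cp}|h|)$. Optimizing in $p$ gives $\|\Sigma_t(\cdot+h)-\Sigma_t\|_{L^1}\lesssim|h|^c$ for some $c\in(0,1)$.

Since $\kappa N^2\le B^2$, bounded nonnegative matrices satisfy
\[
|K_{\Sigma_1}(h)-K_{\Sigma_2}(h)|\lesssim_{M,B}\kappa N^2|\Sigma_1-\Sigma_2|\langle h\rangle^{-4}.
\]
Therefore
\[
\|\Op_N(M)\rho^\kappa_P(t)-\Op_N(M^\kappa)g\|_{L^1}\lesssim_{M,B}P^3\sqrt\kappa+P\kappa N^2(e^{-cP}+N^{-c})\lesssim_{M,B}\kappa^{c/4}.
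\]
This proves Proposition~\ref{prop:diffusion}. \qed

\end{document}
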